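\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\Lg}{\mathfrak{g}}
\newcommand{\Lh}{\mathfrak{h}}
\newcommand{\Lm}{\mathfrak{m}}
\newcommand{\Ln}{\mathfrak{n}}
\newcommand{\Lp}{\mathfrak{p}}
\newcommand{\uG}{\underline{G}}
\newcommand{\uH}{\underline{H}}
\newcommand{\uS}{\underline{S}}
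\newcommand{\depth}{\operatorname{depth}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Lie}{\operatorname{Lie}}
\begin{document}

\title[Shalika germs at bad primes]{Shalika germs at bad primes and the Hales--Moy--Prasad conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hales, Moy and Prasad conjectured that the local character expansion of a representation of depth $d$ of a $p$-adic reductive group is valid at all elements of depth greater than $d$. For large $p$, this and the parallel statement for Shalika germs are theorems of Waldspurger and DeBacker. We disprove both statements for every split group and every $p$-adic field for which $p$ is a bad prime. The counterexamples have arbitrarily large depth, and the expansions still fail after the predicted range is shifted by $v(p)/p$. In the other direction, we prove that for all split groups and all $p$ both expansions hold after a shift by $C\cdot v(p)$, where $C$ depends only on the root datum.
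\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a finite extension of $\Q_p$, with valuation $v$ normalized by $v(F^\times)=\Z$. Thus $v(p)$ is the ramification index of $F$. Let $\uG$ be a split connected reductive group over $F$, and put $G=\uG(F)$ and $\Lg=\Lie G$. For a real number $d$, write $\Lg_d$ (resp. $\Lg_{d+}$) for the union of the Moy--Prasad lattices $\Lg_{x,d}$ (resp. $\Lg_{x,d+}$) over all points $x$ of the building. Write $D_{d+}\subset C_c^\infty(\Lg)$ for the span of the functions that are locally constant by some $\Lg_{x,d+}$.

Two expansions are indexed by the finite set $\CO^G(0)$ of nilpotent orbits. By Shalika \cite{Sh72} and Harish-Chandra \cite{HC99}, the orbital integrals of any $f\in C_c^\infty(\Lg)$ satisfy
\begin{equation}\label{Shalika}
I^G(\gamma,f)=\sum_{\CO\in\CO^G(0)}\Gamma_\CO(\gamma)\,I^G(\CO,f)
\end{equation}
for regular semisimple $\gamma$ close to $0$. By Howe \cite{Ho74} and Harish-Chandra \cite{HC99}, the character of an irreducible smooth representation $\pi$ satisfies
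\begin{equation}\label{LCE}
\Theta_\pi(\exp\gamma)=\sum_{\CO\in\CO^G(0)}c_\CO(\pi)\,\hat I_\CO(\gamma)
\end{equation}
for regular semisimple $\gamma$ close to $0$, where $\hat I_\CO$ is the Fourier transform of $I^G(\CO,\cdot)$. To use either formula one has to know what ``close'' means. The {\bf Hales--Moy--Prasad conjecture} (see \cite{MP94} and the introduction of \cite{De02}) asserts that (\ref{LCE}) holds on all of $\Lg_{\depth(\pi)+}$. Its companion, the {\bf homogeneity conjecture}, asserts that every invariant distribution supported on $\Lg_{d+}$ agrees on $D_{d+}$ with a linear combination of nilpotent orbital integrals. In particular (\ref{Shalika}) should hold for $\gamma\in\Lg_{d+}$ and $f\in D_{d+}$.

Following work of Waldspurger \cite{Wa95} on classical groups, DeBacker \cite{De02} proved both conjectures under hypotheses that are satisfied when $p$ is large. His theorem underlies the character expansions of Kim--Murnaghan \cite{KM03} and Adler--Korman \cite{AK07}, and it drives each step of Tsai's inductive algorithm for Shalika germs \cite{Ts15}. The statements themselves need no restriction on $p$: the homogeneity conjecture involves no exponential map, and $\exp$ converges on $\Lg_{\depth(\pi)+}$ once $\depth(\pi)$ is large.

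Our first main result is that both conjectures are false at every bad prime. Recall that $p$ is {\bf bad} if $p=2$ and the root system has a component not of type {\bf A}, or $p=3$ and it has an exceptional component, or $p=5$ and it has a component of type ${\bf E}_8$. For every such pair $(\uG,F)$ we prove the following.

(i) There is an $f\in D_{(1/p)+}$ whose nilpotent orbital integrals all vanish, and which has a non-zero orbital integral at a regular semisimple element of depth greater than $\frac1p+\frac{v(p)}p$ (Theorem \ref{thmgerm}).

(ii) There are irreducible tempered representations $\pi$ of arbitrarily large depth for which (\ref{LCE}) fails at an element of depth greater than $\depth(\pi)+\frac{v(p)}p$ (Corollary \ref{corLCE}). For $\mathrm{Sp}_4$ and ${\bf G}_2$, among others, they can be taken supercuspidal. No other choice of exponential map repairs this, since we construct a virtual character that vanishes near the identity but not on the predicted range (Theorem \ref{thmchar}).

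Our second main result (Theorem \ref{thmpos}) is a corrected form of the conjectures. There is a constant $C$, depending only on the root datum, such that for every $p$ and every $F$ the expansion (\ref{LCE}) holds on $\Lg_{\depth(\pi)+Cv(p)}$, and (\ref{Shalika}) holds for $\gamma\in\Lg_{d+Cv(p)}$ and $f\in D_{d+}$. Hence at a bad prime the least shift $\Delta$ that makes the Hales--Moy--Prasad conjecture true in large depth satisfies
\[\frac{v(p)}{p}\le\Delta\le C\,v(p).\]
In particular, for a fixed group it is unbounded as $F$ varies.

The smallest example is easy to write down. Let $G=\mathrm{Sp}_4(\Q_2)$, defined by an antidiagonal form, and let $e$ be the sum of the simple root vectors. The function in (i) is supported on
\[e+\Lg\cap\begin{pmatrix}2\Z_2&2\Z_2&\Z_2&\frac12\Z_2\\4\Z_2&2\Z_2&2\Z_2&\Z_2\\4\Z_2&4\Z_2&2\Z_2&2\Z_2\\8\Z_2&4\Z_2&4\Z_2&2\Z_2\end{pmatrix},\]
where it equals $1$ if the upper right entry is integral and $-1$ otherwise.

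The source of the examples is Springer's discovery \cite{Sp66} that, modulo a bad prime, $[e,\Lg]$ misses a direction in height $p+1$. Let $\ell$ be a linear form that detects this direction. We consider a one-parameter family of functions supported near $e$ whose Fourier transforms are supported near $\ell$. At one end of the family the function is very smooth, and at the other end its support is very deep. The main point (Proposition \ref{positive}) is that the inner product of one end with any conjugate of the other is non-negative, so that nothing cancels when we integrate over the group.

We are not aware of an earlier counterexample to either conjecture. For arbitrary $p$, explicit neighborhoods of constancy for characters were found by Meyer and Solleveld \cite{MS12}; see also \cite{AGKS26} for other effective results. For one fixed $F$, the existence of some finite shift is essentially Howe's finiteness theorem \cite{Ho74,HC99} combined with dilation, so the content of Theorem \ref{thmpos} is its uniformity. Its proof follows the descent of Howe and Harish-Chandra, with a weak support condition in the manner of \cite{Wa95,De02}. The uniformity comes from the familiar model-theoretic device of coarsening the valuation on an ultraproduct. The construction of supercuspidal representations from small elliptic cosets, used in Section \ref{secchar}, goes back to Howe's Kirillov theory \cite{Ho77}.

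Section \ref{secprep} fixes notation and collects known facts. The test functions are studied in Section \ref{sectest}. They are applied to Shalika germs in Section \ref{secgerm} and to characters in Section \ref{secchar}. Section \ref{secpos} contains the positive result and is independent of Sections \ref{sectest}--\ref{secchar}.

\section{Preparation in harmonic analysis and root systems}\label{secprep}

Let $\fo$ be the ring of integers of $F$, $\varpi$ a uniformizer, and $q=\#(\fo/\varpi\fo)$. Fix a character $\psi$ of $F$ that is trivial on $\fo$ but not on $\varpi^{-1}\fo$. We write $gX$ for the adjoint action, and put $(gf)(X)=f(g^{-1}X)$ and $\langle f,f'\rangle=\int_\Lg f\overline{f'}$. We identify $\Lg^*$ with $\Lg$ by a non-degenerate invariant form. For a lattice $\Lambda\subset\Lg$ put $\Lambda^\perp=\{\eta\in\Lg^*\,|\,\eta(\Lambda)\subset\fo\}$. The nilpotent cone is denoted by $\CN$.

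We regard $\uG$ as a split group over $\Z$, with split maximal torus $\uS$, root system $\Phi$, a set of simple roots, and Chevalley root vectors $E_\alpha$. Put $K=\uG(\fo)$. Let $\Lg=\bigoplus_i\Lg(i)$ be the grading by height, with $\Lg(0)=\Lie S$. It is defined over $\Z$, and a subscript will indicate the ring of coefficients. We identify the apartment of $S$ with $X_*(\uS)\otimes\mathbb R$, so that
\[\Lg_{x,d}=\varpi^{\lceil d\rceil}\Lg(0)_\fo\oplus\bigoplus_{\alpha\in\Phi}\varpi^{\lceil d-\alpha(x)\rceil}\fo E_\alpha.\]
The sets $\Lg_d$ and $\Lg_{d+}$ are open and closed, and
\begin{equation}\label{AD}
\Lg_d\subset\CN+\Lg_{x,d}
\end{equation}
for every $x$ \cite[Sec. 3]{AD02}. For $d\ge2v(p)$ the exponential map is an equivariant homeomorphism $\Lg_d\to G_d$, which carries $\Lg_{x,d}$ onto $G_{x,d}$ and Haar measure to Haar measure. The depth of $\pi$ is the least $d\ge0$ such that $\pi$ has a non-zero vector fixed by some $G_{x,d+}$. It is preserved by parabolic induction \cite[Thm. 5.2]{MP96}.

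\begin{theorem}[{\cite[Thms. 3.1, 4.4, 16.3]{HC99}}]\label{HC}
(i) A function in $C_c^\infty(\Lg)$ whose regular semisimple orbital integrals all vanish is killed by every invariant distribution.

(ii) Fourier transforms of orbital integrals, and characters of representations of finite length, are locally integrable functions. They are locally constant on the regular semisimple set.
\end{theorem}

We also recall from \cite{HC99} that
\begin{equation}\label{homog}
\hat I_\CO(\varpi^2X)=q^{\dim\CO}\hat I_\CO(X).
\end{equation}
If $P=MN$ is a parabolic subgroup and $\gamma\in\Lm$ is regular semisimple in $\Lg$, then $I^G(\gamma,f)$ is a positive multiple of
\begin{equation}\label{descent}
\int_K\int_{M/Z_M(\gamma)}\int_\Ln f\bigl(k(m\gamma+Z)\bigr)\,dZ\,dm\,dk .
\end{equation}

\begin{definition}
A function $f\in C_c^\infty(\Lg)$ is a {\bf cusp form} if $\int_\Ln f(X+Z)\,dZ=0$ for every proper parabolic subgroup $P=MN$ and every $X\in\Lp$.
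\end{definition}

Since $\Lp$ is the annihilator of $\Ln$, the Fourier transform of a cusp form is a cusp form. By (\ref{descent}), the orbital integrals of a cusp form vanish at the regular semisimple elements that are not elliptic. The next lemma is a standard observation of Harish-Chandra.

\begin{lemma}\label{compact}
Suppose $\uG$ is semisimple and $f$ is a cusp form. For every $\varphi\in C_c^\infty(\Lg)$, the function $g\mapsto\langle g\varphi,f\rangle$ on $G$ has compact support.
\end{lemma}

\begin{proof}
Both $f$ and $\varphi$ have finitely many $K$-translates. By the Cartan decomposition it is enough to show that $\langle g\varphi,f\rangle=0$ for $g=\lambda(\varpi^{-1})$, where $\lambda$ is dominant and $\alpha(\lambda)$ is large for some simple root $\alpha$. Let $\Lg=\bar\Ln\oplus\Lm\oplus\Ln$ be given by the standard maximal parabolic subgroup attached to $\alpha$. Then $g\varphi$ is invariant under a very large lattice in $\Ln$, and the $\bar\Ln$-component of any element of its support is very small. So for $X\in\bar\Ln$ and $Y\in\Lm$,
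\[\int_\Ln(g\varphi)(X+Y+Z)\overline{f(X+Y+Z)}\,dZ=(g\varphi)(X+Y)\int_\Ln\overline{f(Y+Z)}\,dZ=0.\qedhere\]
\end{proof}

Let $e\in\Lg(1)_\Z$ be the sum of the $E_\alpha$ over the simple roots, and let $t_i:\Lg(i)_\Z\to\Lg(i+1)_\Z$ be the map $Y\mapsto[Y,e]$. The map $t_1$ takes differences of coordinates along the edges of the Dynkin diagram, up to sign. When $\Phi$ is irreducible the diagram is a tree, so $t_1$ is onto with kernel $\Z e$. Springer \cite[Sec. 2]{Sp66} proved:
\begin{equation}\label{Springer}
\text{if $p$ is good for $\Phi$, then $t_i\otimes\Fp$ is onto for all $i\ge1$.}
\end{equation}
We call $(\Phi,p)$ {\bf minimal} if it is one of
\[({\bf B}_2,2),\ ({\bf D}_4,2),\ ({\bf G}_2,2),\ ({\bf G}_2,3),\ ({\bf F}_4,3),\ ({\bf E}_6,3),\ ({\bf E}_8,5).\]
For these pairs $p$ is bad for $\Phi$ and good for every proper Levi subsystem. Whenever $p$ is bad for $\Phi$, some standard Levi subsystem is minimal.

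\begin{definition}
An {\bf obstruction} is a non-zero linear form $\ell:\Lg_\Z\to\Z$ that vanishes on $\Lg(i)$ for $i\ne p+1$, has $0\le\ell(E_\beta)<p$ for all $\beta$, and satisfies $\ell([\Lg(p)_\Z,e])\subset p\Z$. Put $\supp\ell=\{\beta\in\Phi\,|\,\ell(E_\beta)\ne0\}$.
\end{definition}

An obstruction for a standard Levi subgroup, extended by zero, is an obstruction for $\uG$. The following lemma is contained in Springer's calculations. We include a short proof.

\begin{lemma}\label{roots}
Suppose $(\Phi,p)$ is minimal. Then $t_i\otimes\Fp$ is bijective for $2\le i<p$, and an obstruction $\ell$ exists. Every simple root occurs in some $\beta\in\supp\ell$.
\end{lemma}

\begin{proof}
For $i\ge1$ the rank of $\Lg(i)_\Z$ is the number of exponents that are at least $i$. No exponent of $\Phi$ lies in $[2,p]$, so $t_2,\dots,t_p$ are square matrices. For ${\bf G}_2$ we have $t_2=\pm2$ and $t_3=\pm3$, which gives the first two claims in that case.

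For $({\bf F}_4,3)$, $({\bf E}_6,3)$, $({\bf E}_8,5)$ let $\alpha$ be the simple root $\alpha_1$, $\alpha_6$, $\alpha_8$ respectively, in Bourbaki's numbering. In each height $2\le i\le p$ exactly one root involves $\alpha$, and for $i<p$ the map $t_i$ sends its root vector to the next one, up to sign. Modulo these vectors $t_i$ is the corresponding map for ${\bf C}_3$, ${\bf D}_5$, ${\bf E}_7$, which is onto modulo $p$ by (\ref{Springer}). This proves the first claim, which is empty for $p=2$.

The restricted power $e^{[p]}\in\Lg(p)_{\Fp}$ commutes with $e$. Outside type ${\bf G}_2$ there is a standard Levi subalgebra of type ${\bf A}_p$, or else one of type ${\bf B}_2$ with $p\le3$. The projection of $e^{[p]}$ to it is the $p$-th power of a Jordan block in $\mathfrak{sl}_{p+1}$ or $\mathfrak{sp}_4$, so it is non-zero. Thus $t_p\otimes\Fp$ is not injective, hence not onto, and $\ell$ exists. If $\supp\ell$ were contained in a proper standard Levi subsystem, then $\ell$ would be an obstruction for that subsystem, contradicting (\ref{Springer}).
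\end{proof}

\section{The test functions}\label{sectest}

In Sections \ref{sectest}--\ref{secchar} we assume that $p$ is bad, and put
\[r=\frac1p,\qquad r'=\frac1p+\frac{v(p)}p.\]
Fix an obstruction $\ell$. Let $\rho^\vee$ be half the sum of the positive coroots and put $x_s=s\rho^\vee$, so that $\alpha(x_s)=s\hgt(\alpha)$. For irrational $s$ the point $x_s$ lies in an open alcove, and $\CI_s:=G_{x_s,0+}$ is a pro-$p$ Iwahori subgroup.

\begin{definition}
For irrational $s>r$, put $d_s=(p+1)s-1$ and
\[\Lambda_s=\Lg_{x_s,d_s}=\bigoplus_i\varpi^{\lceil(p+1-i)s-1\rceil}\Lg(i)_\fo,\qquad f_s(X)=\psi(\ell(X))\,1_{e+\Lambda_s}(X).\]
\end{definition}

Note that $e\in\Lg_{x_s,s}$ and $d_s>s$. The part of $\Lambda_s$ of height $p+1$ is $\varpi^{-1}\Lg(p+1)_\fo$, and $\psi\circ\ell$ is trivial on $\Lg_{x_s,d_s+}$. The group $\CI_s$ acts trivially on each $\Lg_{x_s,d}/\Lg_{x_s,d+}$. Therefore for $g\in\CI_s$ we have
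\begin{equation}\label{conj}
(gf_s)(X)=\psi(\ell(X-ge))\,1_{ge+\Lambda_s}(X),\qquad ge+\Lambda_s\subset e+\Lg_{x_s,s+}.
\end{equation}
This has two consequences, for every $g\in\CI_s$:

(a) On the support of $gf_s$, the coordinate along each simple root lies in $1+\varpi\fo$.

(b) For $\beta\in\supp\ell$, the integral of $gf_s$ over any line $X+FE_\beta$ is zero.

\begin{lemma}\label{vanish}
All nilpotent orbital integrals of $f_s$ vanish. If $(\Phi,p)$ is minimal, then $f_s$ is a cusp form.
\end{lemma}

\begin{proof}
For a cocharacter $\lambda$, let $\Lg^\lambda_{\ge j}$ be the sum of its weight spaces of weight at least $j$. By Ranga Rao's formula \cite{Ra72}, a nilpotent orbital integral is a superposition of integrals over affine spaces $Y+\Lg^\lambda_{\ge3}$ with $Y\in\Lg^\lambda_{\ge2}$. We have $G=\CI_sN_G(S)P$ for every standard parabolic subgroup $P$. So, after replacing $f_s$ by some $gf_s$ with $g\in\CI_s$, we may assume that $\lambda\in X_*(\uS)$. If the support of $gf_s$ meets $\Lg^\lambda_{\ge2}$, then (a) gives $\alpha(\lambda)\ge2$ for all simple $\alpha$. Then $E_\beta\in\Lg^\lambda_{\ge3}$ for $\beta\in\supp\ell$, and the integral vanishes by (b).

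In the same way, for the second claim it suffices to consider $gf_s$ and a proper parabolic subgroup $P=MN$ containing $S$. If the support of $gf_s$ meets $\Lp$, then $P$ is standard by (a). By Lemma \ref{roots} some $\beta\in\supp\ell$ has $E_\beta\in\Ln$, and (b) applies.
\end{proof}

Fix an irrational $s_0>r$ so close to $r$ that $x_r$ lies in the closure of the alcove of $x_{s_0}$ and
\begin{equation}\label{Lambda0}
\Lambda_{s_0}=\Lg_{x_r,r+}+\bigoplus_{i>p}\bigl(\Lg(i)\cap\Lg_{x_r,r}\bigr).
\end{equation}
We write $\phi=\phi^G$ for $f_{s_0}$. The part of $\Lambda_{s_0}$ of height $1$ is $\varpi\Lg(1)_\fo$, and the part of height $i$ is $\Lg(i)_\fo$ for $2\le i\le p$.

\begin{lemma}\label{ends}
(i) The function $\phi$ is locally constant by $\Lg_{x_r,r+}$ and invariant under $\CI_{s_0}$.

(ii) If $s<r'$ is close enough to $r'$, then $f_s$ is supported on $\Lg_{r'+}$.
\end{lemma}

\begin{proof}
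(i) By (\ref{Lambda0}), $\phi$ is a function on $V=\Lg_{x_r,r}/\Lg_{x_r,r+}$. This space is graded by the heights congruent to $1$ modulo $p$, and $\phi$ is supported on $e+\bigoplus_{i>p}V(i)$. The group $\CI_{s_0}$ acts on $V$ through a group generated by root elements of heights $p,2p,\dots$. They preserve the support. They change the component of height $p+1$ only by terms $[Y,e]$ with $Y\in\varpi^{-1}\Lg(p)_\fo$, and $\ell([Y,e])\in p\varpi^{-1}\fo\subset\fo$.

(ii) Let $h-1$ be the largest height of a root, and put $\tau=(ps-1)/h$. Then $e\in\Lg_{x_{s+\tau},s+\tau}$. Since $d_s-(h-1)\tau=s+\tau$, this lattice also contains $\Lambda_s$. As $s\to r'$ we have $s+\tau\to r'+v(p)/h>r'$.
\end{proof}

For the rest of this section we assume that $\uG$ is semisimple, that $(\Phi,p)$ is minimal, and that $s$ is irrational with $s_0\le s<r'$. Let $U$ be the group generated by the positive root subgroups, and $U_i$ the subgroup generated by those of height at least $i$. Thus $U_i/U_{i+1}\cong\Lg(i)$. If $u\in U_i$ has image $Y\in\Lg(i)$ and $X\in e+\Lg(\ge2)$, then
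\begin{equation}\label{leading}
uX\equiv X+[Y,e]\pmod{\Lg(\ge i+2)}.
\end{equation}

\begin{lemma}\label{phase}
Let $u\in U\cap\CI_s$ satisfy $ue\in e+\Lambda_{s_0}+\Lg(\ge p+2)$. Then $\ell(ue)\in\fo$.
\end{lemma}

\begin{proof}
The hypothesis gives $\ell(ue)\in\varpi^{-1}\fo$, and it says that the components of $ue$ of height at most $p$ are integral. Let $U'\subset U$ be the stabilizer of $e+\Lg(\ge p+1)$. The map $u\mapsto\ell(ue)$ is a homomorphism on $U'$.

By Lemma \ref{roots} the maps $t_1,\dots,t_{p-1}$ are onto over $\fo$. Applying (\ref{leading}) repeatedly, we find $u'\in U(\fo)\subset\CI_s$ with $u'u\in U'$. Replacing $u$ by $u'u$ changes $\ell(ue)$ by an element of $\fo$. So we may assume that $u\in U'$.

The image of $u$ in $U/U_2$ is then killed by $t_1$, so it equals $ce$ for some $c\in F$, and $v(c)>-s$. Start from an element of $U(\Z)$ with image $e$ in $U/U_2$ and correct it using $t_2,\dots,t_{p-1}$. This gives $u_1\in U(\Z_{(p)})\cap U'$ with image $e$. Put $\kappa=\ell(u_1e)\in\Z_{(p)}$. Let $u_c$ be the conjugate of $u_1$ by the element $\rho^\vee(c)$ of the adjoint group, with $u_c=1$ if $c=0$. Then $u_c\in U'\cap\CI_s$ and $\ell(u_ce)=\kappa c^p$.

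The element $uu_c^{-1}$ lies in $U'\cap U_2$. Since $t_2,\dots,t_{p-1}$ are injective, (\ref{leading}) shows that it lies in $U_p$. If $Y\in\Lg(p)$ is its image, then
\[\ell(ue)=\ell([Y,e])+\kappa c^p.\]
The coordinates of $Y$ and the number $c^p$ have valuation greater than $-ps>-v(p)-1$, so they lie in $p^{-1}\fo$. Hence $\ell([Y,e])\in\fo$, and therefore $\kappa c^p\in\varpi^{-1}\fo$. If $p$ divides $\kappa$, then $\kappa c^p\in\fo$. Otherwise $\kappa$ is a unit, so $p\,v(c)\ge-1$ and again $\kappa c^p\in\fo$.
\end{proof}

Let $A=\Aut(\uG)(F)$. The image of $G$ in $A$ is an open normal subgroup of finite index. The group $A$ acts on the building, permutes the Moy--Prasad lattices accordingly, and preserves Haar measure on $\Lg$.

\begin{proposition}\label{positive}
We have $\langle a\phi,f_s\rangle\ge0$ for all $a\in A$, with strict inequality for $a=1$.
\end{proposition}

\begin{proof}
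By the Bruhat decomposition we can write $a=gng'$, where $g\in\CI_s$, $g'\in\CI_{s_0}$, and $n\in A$ normalizes $\uS$. By Lemma \ref{ends}(i) we have $\langle a\phi,f_s\rangle=\langle n\phi,g^{-1}f_s\rangle$. Suppose that this is non-zero. We first show that $n\phi=\phi$.

Put $z=nx_{s_0}$, a point of the apartment. The support of $n\phi$ lies in $\Lg_{z,s_0}$ and meets the support of $g^{-1}f_s$. By (a),
\begin{equation}\label{ineq}
\alpha(z)\ge s_0\quad\text{for every simple root }\alpha.
\end{equation}
By (\ref{conj}), translation by $Y\in\Lambda_s\cap n\Lambda_{s_0}$ multiplies the integrand of $\langle n\phi,g^{-1}f_s\rangle$ by $\psi(\ell(n^{-1}Y)-\ell(Y))$. Hence
\begin{equation}\label{agree}
\psi(\ell(n^{-1}Y))=\psi(\ell(Y))\quad\text{for all }Y\in\Lambda_s\cap n\Lambda_{s_0}.
\end{equation}
Let $\beta\in\supp\ell$. If $\beta(z)>(p+1)s_0$, then $\varpi^{-1}\fo E_\beta$ lies in $\Lambda_s\cap\Lg_{z,d_{s_0}+}$. On this group the left side of (\ref{agree}) is trivial and the right side is not. So $\beta(z)\le(p+1)s_0$. Now $\beta$ is a sum of $p+1$ simple roots, and every simple root occurs in some such $\beta$. Therefore equality holds throughout (\ref{ineq}), that is, $z=x_{s_0}$.

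The element $n$ acts on the apartment by $x\mapsto wx+b$ with $w$ and $b$ rational. Since $s_0$ is irrational, $nx_{s_0}=x_{s_0}$ forces $w\rho^\vee=\rho^\vee$ and $b=0$. Thus $n$ preserves $\Lambda_{s_0}$ and every $\Lg(i)_\fo$. The height one component of a common point of the two supports shows that $ne-e\in\varpi\Lg(1)_\fo\subset\Lambda_{s_0}$. By (\ref{agree}), $n$ preserves the character $\psi\circ\ell$ of $\varpi^{-1}\Lg(p+1)_\fo$. This proves that $n\phi=\phi$.

Consequently $a\phi=g\phi$. The Iwahori factorization writes $g=u^{-1}\bar b$, where $u\in U\cap\CI_s$ and $\bar b\in\CI_s$ lies in the opposite Borel subgroup. Since $s\ge s_0$ we have $\bar b\in\CI_{s_0}$, so $a\phi=u^{-1}\phi$. By (\ref{conj}),
\[\langle a\phi,f_s\rangle=\langle\phi,uf_s\rangle=\psi(\ell(ue))\cdot\vol\bigl((e+\Lambda_{s_0})\cap(ue+\Lambda_s)\bigr).\]
The intersection is non-empty, so $ue\in e+\Lambda_{s_0}+\Lambda_s$. In heights at most $p+1$ the lattice $\Lambda_s$ is contained in $\Lambda_{s_0}$. Lemma \ref{phase} now gives $\psi(\ell(ue))=1$. Finally, $\langle\phi,f_s\rangle=\vol(\Lambda_{s_0}\cap\Lambda_s)>0$.
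\end{proof}

\section{Counterexample for Shalika germs}\label{secgerm}

Now $\uG$ is again any split group for which $p$ is bad. Fix a standard parabolic subgroup $P=MN$ such that the root system of $M$ is minimal for $p$. Let $\uH$ be the derived group of $\underline M$, with Lie algebra $\Lh$, and put $A=\Aut(\uH)(F)$. Choose an obstruction for $\uH$ and extend it by zero. We obtain functions $\phi^H$, $\phi^M$ and $\phi^G$, and $\phi^H$ is the restriction of $\phi^M$ to $\Lh$. For a regular elliptic $\gamma\in\Lh$ put
\[I^A(\gamma,f)=\int_Af(a\gamma)\,da.\]
This is a finite sum of orbital integrals for $H$.

\begin{proposition}\label{elliptic}
There is a regular elliptic $\gamma\in\Lh_{r'+}$ such that $I^A(\gamma,\phi^H)\ne0$ and $I^A(\varpi^{2j}\gamma,\phi^H)=0$ for all $j\ge1$.
\end{proposition}

\begin{proof}
Take $f_s\in C_c^\infty(\Lh)$ as in Lemma \ref{ends}(ii). By Lemmas \ref{vanish} and \ref{compact}, the formula $T(\varphi)=\int_A\langle a\varphi,f_s\rangle\,da$ defines an $A$-invariant distribution on $\Lh$. It is supported on $\Lh_{r'+}$, and $T(\phi^H)>0$ by Proposition \ref{positive}. Let $a_1,\dots,a_m$ represent $A$ modulo the image of $H$. Then $T$ is non-zero on $1_{\Lh_{r'+}}\sum_ia_i\phi^H$. By Theorem \ref{HC}(i), this function has a non-zero orbital integral at some regular semisimple $\gamma$. Necessarily $\gamma\in\Lh_{r'+}$, and $\gamma$ is elliptic because each $a_i\phi^H$ is a cusp form. Thus $I^A(\gamma,\phi^H)\ne0$.

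The nilpotent orbital integrals of each $a_i\phi^H$ vanish by Lemma \ref{vanish}. So (\ref{Shalika}) gives $I^A(\varpi^{2j}\gamma,\phi^H)=0$ for large $j$. Replace $\gamma$ by the last $\varpi^{2j}\gamma$ at which this integral is non-zero.
\end{proof}

\begin{theorem}\label{thmgerm}
Let $\uG$ be split and let $p$ be bad for $\uG$. The function $\phi^G$ lies in $D_{r+}$ and all its nilpotent orbital integrals vanish, but $I^G(\gamma,\phi^G)\ne0$ for some regular semisimple $\gamma\in\Lg_{r'+}$. In particular the homogeneity conjecture is false for every $d\in[r,r']+\Z$.
\end{theorem}

\begin{proof}
The first two claims are Lemmas \ref{ends}(i) and \ref{vanish}. By Proposition \ref{elliptic}, $I^M(\gamma,\phi^M)\ne0$ for some regular elliptic $\gamma\in\Lh_{r'+}$. Since orbital integrals are locally constant, we may move $\gamma$ slightly inside $\Lm_{r'+}$ so that it becomes regular in $\Lg$.

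We apply (\ref{descent}). Write $k\in K$ as $gnb$ with $g\in\CI_{s_0}$, $n\in N_G(S)$ and $b\in P$. By (a), the function $\phi^G$ vanishes on $k\Lp$ unless $nPn^{-1}=P$. So only the non-empty open set $K\cap\CI_{s_0}P$ contributes. For $k$ in this set, the two inner integrals give a positive multiple of their value at $k=1$. The lattice $\Lambda_{s_0}$ is compatible with the root space decomposition and $\ell$ vanishes on $\Ln$. Hence $\int_\Ln\phi^G(Y+Z)\,dZ$ is a positive constant times $\phi^M(Y)$ for $Y\in\Lm$. Thus $I^G(\gamma,\phi^G)$ is a positive multiple of $I^M(\gamma,\phi^M)\neq0$. The last claim follows by dilating by powers of $\varpi$.
\end{proof}

\begin{remark}
Each step of the algorithm in \cite[Sec. 3]{Ts15} applies (\ref{Shalika}) to a function in $D_{d+}$ and an element of depth greater than $d$. The theorem shows that the general statement used in this step does not extend to bad primes. When $v(p)\ge p$ it fails for every real number $d$.
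\end{remark}

\section{Counterexample for characters}\label{secchar}

We keep the notation of Section \ref{secgerm}.

\begin{theorem}\label{thmchar}
Let $\uG$ be split and let $p$ be bad for $\uG$. For every sufficiently large integer $n$ there is a $\Z$-linear combination $\Theta$ of characters of irreducible tempered representations of $G$, each of depth at most $n+r$, such that $\Theta$ vanishes on a neighborhood of the identity but does not vanish on $G_{(n+r')+}$. The depths of these representations tend to infinity with $n$. If $(\Phi,p)$ is minimal, they are supercuspidal.
\end{theorem}

\begin{proof}
Define integers $a_j$ by $\sum_ja_jt^j=\prod_{i=0}^{\dim G}(t-q^i)$. Then $a_0\ne0$. By (\ref{homog}), for every nilpotent orbit $\CO$ in $\Lm$,
\begin{equation}\label{kill}
\sum_ja_j\hat I_\CO(\varpi^{2j}X)=0.
\end{equation}

{\it Step 1: an elliptic functional.} Take $\gamma$ from Proposition \ref{elliptic} and consider the invariant distribution $\nu=\sum_ja_jI^A(\varpi^{2j}\gamma,\cdot)$ on $\Lh$. We have $\nu(\phi^H)\ne0$. Write $\phi^H(X)=\int_{\Lh^*}\check\phi(\eta)\psi(\eta(X))\,d\eta$. Then $\check\phi$ is a cusp form supported on $(\Lh_{x,r+})^\perp$, where $x$ denotes the point $x_r$ for $H$, or for $M$. By Theorem \ref{HC}(ii) we have $\nu(\phi^H)=\int\check\phi\,\hat\nu$ for an invariant locally integrable function $\hat\nu$. By the Weyl integration formula the non-elliptic set contributes zero. So $\hat\nu(\eta)\ne0$ for some regular elliptic $\eta\in(\Lh_{x,r+})^\perp$.

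Since $\Lh_{x,r+}=\Lh\cap\Lm_{x,r+}$, we can extend $\eta$ to an element of $(\Lm_{x,r+})^\perp$. Let $\Lambda=\Lm_{x,-b}$ for a large integer $b$. Then $\eta+\Lambda^\perp$ consists of regular elliptic elements of $\Lm^*$, and $\hat\nu$ is constant on its image in $\Lh^*$. Put $\xi=(\psi\circ\eta)\cdot1_\Lambda\in C_c^\infty(\Lm)$. The number $\nu(\xi|_\Lh)$ is the average of $\hat\nu$ over that image, so it is non-zero.

Let $Z_1$ be the group of all $\lambda(\varpi)$, where $\lambda$ is a central cocharacter of $M$. It is discrete and cocompact in the center of $M$. On the regular elliptic set of $\Lm$ define locally constant functions
\begin{equation}\label{theta}
\theta(X)=\int_{M/Z_1}\xi(mX)\,dm,\qquad\vartheta(X)=\sum_ja_j\theta(\varpi^{2j}X).
\end{equation}
The map $N_G(M)/Z_1\to A$ has compact kernel and open image of finite index. Splitting the integrals in $\nu(\xi|_\Lh)$ along the cosets of this image, we find $X_0\in A\gamma$ with
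\begin{equation}\label{Wsum}
\sum_{w\in N_G(M)/M}\vartheta(wX_0)\ne0.
\end{equation}
We move $X_0$ slightly inside $\Lm_{r'+}$ so that it is also regular in $\Lg$.

{\it Step 2: supercuspidal representations of $M$.} For large $n$, put $J_n=\exp(\varpi^n\Lambda)=M_{x,n-b}$. By the Campbell--Hausdorff formula, $\chi_n(\exp\varpi^nX)=\psi(\eta(X))$ is a character of $J_n$. It is trivial on $M_{x,(n+r)+}$. Extend it trivially to $Z_1J_n$, and let $\Pi_n$ be the representation of $M$ compactly induced from it.

Let $N'$ be the unipotent radical of any proper parabolic subgroup of $M$. If $\chi_n$ were trivial on $J_n\cap N'$, then $\eta+\Lambda^\perp$ would meet the annihilator of $\Ln'$, which contains no regular elliptic element. By Mackey's formula, all proper Jacquet modules of $\Pi_n$ therefore vanish. The representation $\Pi_n$ is finitely generated, unitarizable and trivial on $Z_1$. Hence it is a finite direct sum of irreducible unitary supercuspidal representations. Each summand contains $\chi_n$ by Frobenius reciprocity, so it has depth at most $n+r$.

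Suppose that a summand has depth at most $d$, where $d\ge2v(p)$. It is spanned by vectors fixed by groups $M_{z,d+}$, so $\chi_n$ is trivial on some $J_n\cap M_{z,d+}$. This means that $\varpi^{-n}(\eta+\Lambda^\perp)$ meets $(\Lm_{z,d+})^\perp$. The discriminant is bounded on $\bigcup_z(\Lm_{z,d+})^\perp$ and is bounded away from zero on $\eta+\Lambda^\perp$. So $n$ is bounded in terms of $d$. Thus the depths tend to infinity with $n$.

For a test function $f$ supported on $M_{2v(p)}$, the Frobenius formula reads
\[\vol(J_n)\,\Theta_{\Pi_n}(f)=\int_{M/Z_1}\int_{J_n}f(mym^{-1})\chi_n(y)\,dy\,dm.\]
Substituting $y=\exp(\varpi^nX)$, we see that
\[\vol(J_n)\,\Theta_{\Pi_n}(\exp\varpi^nX)=\theta(X)\qquad(\varpi^nX\in\Lm_{2v(p)}),\]
where $\theta$ represents the distribution $\varphi\mapsto\int_{M/Z_1}\int_\Lm\varphi(mX)\xi(X)\,dX\,dm$. This function does not depend on $n$, and on the regular elliptic set it is given by (\ref{theta}). By (\ref{LCE}) for the summands of $\Pi_n$, it is a linear combination of the $\hat I_\CO$ near $0$. Put
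\[\Theta^M=\sum_ja_j\vol(J_{n-2j})\,\Theta_{\Pi_{n-2j}}.\]
Then $\Theta^M(\exp\varpi^nX)=\sum_ja_j\theta(\varpi^{2j}X)$. By (\ref{kill}), $\Theta^M$ vanishes near the identity.

{\it Step 3: induction.} Let $\Theta$ be the normalized parabolic induction of $\Theta^M$ from $P$ to $G$. Up to a non-zero scalar it is a $\Z$-linear combination of irreducible tempered characters, whose depths are those found in Step 2. We use van Dijk's formulas \cite{vD72}. The value of $\Theta$ on a test function is the value of $\Theta^M$ on its constant term along $P$, so $\Theta$ vanishes near the identity. At a $G$-regular element $y$ that is elliptic in $M$, the value $\Theta(y)$ is a positive multiple of $\sum_{w\in N_G(M)/M}\Theta^M(wyw^{-1})$. For $y=\exp(\varpi^nX_0)\in G_{(n+r')+}$ this sum is (\ref{Wsum}), which is non-zero.
\end{proof}

\begin{corollary}\label{corLCE}
Let $\uG$ be split and let $p$ be bad for $\uG$. There are irreducible tempered representations $\pi$ of $G$, of arbitrarily large depth, for which (\ref{LCE}) does not hold on $\Lg_{(\depth(\pi)+v(p)/p)+}$. If $(\Phi,p)$ is minimal, they can be taken supercuspidal. In particular the Hales--Moy--Prasad conjecture is false for $G$.
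\end{corollary}

\begin{proof}
Suppose that (\ref{LCE}) holds on $\Lg_{(n+r')+}$ for every $\pi$ occurring in $\Theta$. Then on this set $\Theta\circ\exp$ is a linear combination of the $\hat I_\CO$ that vanishes near $0$. By (\ref{homog}) each homogeneous part of the combination vanishes identically, which contradicts the theorem. So (\ref{LCE}) fails on $\Lg_{(n+r')+}$ for one such $\pi$. Finally $\depth(\pi)+v(p)/p\le n+r'$.
\end{proof}

\begin{remark}
The statement of Theorem \ref{thmchar} does not involve the exponential map. So the proof of the corollary applies with $\exp$ replaced by any homeomorphism $\Lg_{(n+r')+}\to G_{(n+r')+}$ that sends $0$ to $1$.
\end{remark}

\section{Homogeneity up to a power of \texorpdfstring{$p$}{p}}\label{secpos}

In this section the root datum is fixed, while $p$ and $F$ are arbitrary. A {\bf constant} is a positive integer that depends on neither $p$ nor $F$.

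\begin{theorem}\label{thmpos}
There is a constant $C$ with the following properties.

(i) For every real $d$, every invariant distribution supported on $\Lg_{d+Cv(p)}$ agrees on $D_{d+}$ with a linear combination of nilpotent orbital integrals.

(ii) For every irreducible smooth representation $\pi$ of $G$, the expansion (\ref{LCE}) holds on $\Lg_{\depth(\pi)+Cv(p)}$.
\end{theorem}

Put $L=\Lg_\fo$. Let $\CN_i$ be the closed $\Q$-subvariety of nilpotent elements whose orbit has dimension at most $i$, with $\CN_{-1}=\emptyset$. We use the same symbol for its set of $F$-points. For an integer $a\geq1$ put
\[\Omega_{i,a}=\{Y\in\CN_i\cap p^{-a}L\;|\;Y\notin\CN_{i-1}+p^aL\}.\]
All the uniformity in the theorem comes from the following lemma.

\begin{lemma}\label{uniform}
Fix $i$ and $a$. Each of the following holds for all sufficiently large constants $b$.

(i) For $Y\in\CN\cap L$ there is $g\in G$ with $Y\in p\cdot gL$ and $p^bL\subset gL\subset L+p^{-b}[L,Y]$.

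(ii) If $Y\in\Omega_{i,a}$ and $Y'\in\CN_i\cap(Y+p^bL)$, then $Y'\in KY$.

(iii) If $Y,Y'\in\Omega_{i,a}$ are $G$-conjugate, then $Y'=gY$ for some $g\in G$ with $p^bL\subset gL\subset p^{-b}L$.
\end{lemma}

\begin{proof}
Each statement becomes weaker as $b$ grows. Suppose that one of them fails for every $b$, over a field $F_b$ of residue characteristic $p_b$. Let $F^*$ be a non-principal ultraproduct of the $F_b$. It has a Henselian valuation ring $\fo^*$ and an element $p=(p_b)$. Write $L$ for $\Lg_{\fo^*}$. We obtain elements $Y$ and, where relevant, $Y'$ over $F^*$ that satisfy the hypothesis and violate the conclusion for every positive integer $b$.

Let $R=\fo^*[1/p]$. This is a Henselian valuation ring with maximal ideal $\fq=\bigcap_np^n\fo^*$. Every non-zero integer divides a power of $p$ in $\fo^*$, so the residue field $E=R/\fq$ has characteristic zero. Therefore $R\to E$ has a section, by which we regard $E$ as a subfield of $R$. The field $E$ has the non-trivial Henselian valuation ring $\bar\fo=\fo^*/\fq$, and the section maps $\bar\fo$ into $\fo^*$. A bar will denote reduction modulo $\fq$. Every $g\in\uG(R)$ satisfies $p^bL\subset gL\subset p^{-b}L$ for some $b$.

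(i) By the Jacobson--Morozov theorem there is a cocharacter $\lambda$ over $E$ with $\bar Y\in\Lg^\lambda_{\ge2}$ and $\Lg^\lambda_{\ge1}\subset[\Lg,\bar Y]$. (Take $\lambda=0$ if $\bar Y=0$.) These properties depend only on the filtration defined by $\lambda$. By the Iwasawa decomposition of $\uG(E)$ we may therefore assume that $\lambda$ is defined over $\bar\fo$. Then $L=\bigoplus L_j$ is graded by $\lambda$, and $g=\lambda(p^{-1})$ satisfies $gL=\bigoplus p^{-j}L_j$. Thus $\bar Y\in p\cdot gL$, and $gL\subset L+p^{-b}[L,\bar Y]$ for some $b$. Since $Y-\bar Y\in\fq L$, both statements remain true with $Y$ in place of $\bar Y$. This is a contradiction.

For (ii) and (iii), let $\mathbf O=\CN_i\smallsetminus\CN_{i-1}$. Geometrically this is a disjoint union of finitely many open and closed orbits. So the map $\uG\times\mathbf O\to\mathbf O\times\mathbf O$, $(g,X)\mapsto(X,gX)$, is smooth over $\Q$. If $Y\in\Omega_{i,a}$, then $Y\in\CN_i(R)$. Also $\bar Y\notin\CN_{i-1}$, because $Y-\bar Y\in p^aL$. Hence $Y\in\mathbf O(R)$. By Hensel's lemma, two points of $\mathbf O(R)$ with the same reduction are conjugate under $\ker(\uG(R)\to\uG(E))\subset\uG(\fo^*)$. In case (ii) we have $\bar Y'=\bar Y$, so this is already a contradiction.

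In case (iii), $Y$ and $Y'$ are $\uG(R)$-conjugate to $\bar Y$ and $\bar Y'$. So the smooth $E$-variety $\mathbf X=\{g\in\uG\,|\,g\bar Y=\bar Y'\}$ has an $F^*$-point. A smooth compactification of $\mathbf X$ then has an $R$-point, hence an $E$-point. By the implicit function theorem over the Henselian field $E$, the $E$-points are Zariski dense in the component through this point. Hence $\mathbf X(E)\ne\emptyset$. So $Y$ and $Y'$ are conjugate under $\uG(R)$, a contradiction.
\end{proof}

Let $D\subset C_c^\infty(\Lg)$ be the span of the functions that are locally constant by $gL$ for some $g\in G$. Let $\CC_a$ be the space of functions supported on $p^{-a}L$ and locally constant by $p^aL$.

\begin{proposition}\label{weak}
There is a constant $B$ with the following property. Let $T$ be an invariant distribution on $\Lg$ such that
\begin{equation}\label{star}
T(1_{Y+p^BL})=0\quad\text{whenever }k\ge0,\ Y\in p^{-k}L\text{ and }Y\notin\CN+p^{B-k}L.
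\end{equation}
Then $T$ agrees on $D$ with a linear combination of nilpotent orbital integrals.
\end{proposition}

\begin{proof}
Let $f\in D$ have vanishing nilpotent orbital integrals. We must show that $T(f)=0$. Call two functions equivalent if every invariant distribution satisfying (\ref{star}) takes the same value on them. Nilpotent orbital integrals satisfy (\ref{star}), so we may replace $f$ by any equivalent function. The constants in the two steps below do not depend on $B$, which is chosen at the end.

{\it Step 1.} Take $b$ from Lemma \ref{uniform}(i) and assume that $B>b$. We claim that $f$ is equivalent to a function in $\CC_{2b}$. By conjugation and induction on $k$, it suffices to prove the following: if $Y\in p^{-k}L$ and $k>2b$, then $1_{Y+L}$ is equivalent to a function on $p^{1-k}L/L$.

If $Y\notin\CN+p^{b+1-k}L$, then $1_{Y+L}$ is equivalent to zero by (\ref{star}). Otherwise $p^kY\in Y_0+p^{b+1}L$ for some $Y_0\in\CN\cap L$. Let $g$ be given by Lemma \ref{uniform}(i) for $Y_0$. Since $k>2b$, for $Z\in p^{k-b}L$ we have $\exp(Z)(Y+L)=Y+[Z,Y]+L$. Hence $1_{Y+L}$ is equivalent to a multiple of $1_{Y+L'}$, where
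\[L'=L+[p^{k-b}L,Y]=L+p^{-b}[L,Y_0]\supset gL.\]
Moreover $Y+L'\subset p^{-k}Y_0+p^{b+1-k}L\subset p^{1-k}gL$. Conjugating by $g^{-1}$ proves the claim.

{\it Step 2.} We show by induction on $i$ that, for some constant $a$, the function $f$ is equivalent to an element of $\CC_a$ that vanishes on $\CN_i$. Step 1 is the case $i=-1$. Suppose that $f\in\CC_a$ vanishes on $\CN_{i-1}$. By averaging we may assume that $f$ is $K$-invariant. Take $b\ge a$ satisfying Lemma \ref{uniform}(ii) and (iii). We have $\supp(f)\cap\CN_i\subset\Omega_{i,a}$. By (ii) and compactness, $f|_{\CN_i}$ is a finite linear combination of functions $1_{KY}$ with $Y\in\Omega_{i,a}$.

Suppose that two of these $K$-orbits, $KY$ and $KY'$, lie in the same $G$-orbit. Take $g$ as in (iii) and put $\varphi=1_{Y+p^{2b}L}$. Then $g\varphi$ is supported on $Y'+p^bL$ and is locally constant by $p^{3b}L$. The $K$-average of $\varphi-g\varphi$ lies in $\CC_{3b}$ and is equivalent to zero. By (ii), its restriction to $\CN_i$ is $c\,1_{KY}-c'1_{KY'}$ with $c,c'>0$. By subtracting multiples of such functions, we arrange that $f\in\CC_{3b}$ and that $f|_{\CN_i}$ involves at most one $K$-orbit in each $G$-orbit. Since the nilpotent orbital integrals of $f$ vanish, we then have $f|_{\CN_i}=0$.

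In the end $f\in\CC_a$ vanishes on $\CN$, hence on $\CN+p^aL$, for some constant $a$. If $B\ge2a$, then (\ref{star}) with $k=a$ gives $T(f)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmpos}]
Every point of the building is conjugate to a point $x$ of the apartment with $|\alpha(x)|\le1$ for all roots $\alpha$. For such $x$ we have
\begin{equation}\label{compare}
\Lg_{0,d+1}\subset\Lg_{x,d}\subset\Lg_{0,d-1}.
\end{equation}

(i) After dilating by a power of $\varpi$ we may assume that $-3<d\le-2$. Then $D_{d+}\subset D$ by (\ref{compare}). If $C\ge B+3$, then $\Lg_{d+Cv(p)}\subset\CN+p^BL$ by (\ref{AD}). A distribution supported on this set satisfies (\ref{star}), so Proposition \ref{weak} applies.

(ii) We use an invariant form $(\cdot\,,\cdot)$ that is defined over $\Q$ and integral on $\Lg_\Z$. There is a constant $c$ with $L\subset L^\perp\subset p^{-c}L$, and then $[L^\perp,L^\perp]\subset p^{-c}L^\perp$. For $m\ge c+2$ the set $K_m=\exp(p^mL^\perp)$ is a group. For $m,m'\ge c+2$ the Campbell--Hausdorff formula gives
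\begin{equation}\label{BCH}
\log(\exp X\exp Z)\in X+Z+p^{m+m'-c-1}L^\perp\qquad(X\in p^{m'}L^\perp,\ Z\in p^mL^\perp).
\end{equation}
Put $j_0=\lceil\depth(\pi)/v(p)\rceil+c+2$ and $j=j_0+2B$. By (\ref{compare}), $\pi$ has a non-zero $K_{j_0}$-fixed vector. Let $\sigma$ be the invariant distribution on $\Lg$ that equals $\Theta_\pi\circ\exp$ on $\Lg_{2v(p)}$ and vanishes elsewhere. Define an invariant distribution by $T(f)=\sigma(\hat f_j)$, where $f_j(Y)=f(p^jY)$. We check that $T$ satisfies (\ref{star}).

Let $Y\in p^{-k}L$ with $k\ge0$, and suppose that $T(1_{Y+p^BL})\ne0$. Then $\Theta_\pi(\zeta)\ne0$, where $\zeta$ is the function on $K_{j-B}$ given by $\zeta(\exp X)=\psi(p^{-j}(Y,X))$. Put $m=j+k-B$. Since $j\ge2B+c+1$, formula (\ref{BCH}) shows that $\zeta(yy')=\zeta(y)\zeta(y')$ for $y\in K_{j-B}$ and $y'\in K_m$. So $\zeta|_{K_m}$ is a character, and its inverse occurs in $\pi$. As $\pi$ is spanned by the translates of a $K_{j_0}$-fixed vector, $\zeta$ is trivial on $K_m\cap gK_{j_0}g^{-1}$ for some $g\in G$. That is,
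\[p^{-j}Y\in(p^mL^\perp\cap p^{j_0}gL^\perp)^\perp=p^{-m}L+p^{-j_0}gL.\]
By (\ref{AD}) we get $Y\in p^{B-k}L+p^{2B}gL\subset\CN+p^{B-k}L$. This proves (\ref{star}).

By Proposition \ref{weak}, $\sigma$ agrees with a single linear combination of the $\hat I_\CO$ on all test functions supported on some $p^jgL^\perp$. By (\ref{compare}) these lattices cover $\Lg_{jv(p)+1}$. This combination agrees with the right side of (\ref{LCE}) near $0$, hence everywhere by (\ref{homog}). Finally $jv(p)+1\le\depth(\pi)+Cv(p)$ for $C=2B+c+4$.
\end{proof}

\begin{remark}
The proof of Lemma \ref{uniform} gives no value for $C$. For a fixed group and a bad prime, Corollary \ref{corLCE} and Theorem \ref{thmpos} determine the order of growth of the optimal shift as $F$ varies, but we do not know its exact value.
\end{remark}

\end{document}
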